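\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\newcommand{\e}{\epsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\ord}{\operatorname{ord}}
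\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spec}{\operatorname{Spec}}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[Subexponential Mordell--Lang bounds]{Covers of Semiabelian
Varieties, Subexponential Mordell--Lang Bounds, and the Bombieri--Lang
Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The uniform Mordell--Lang bound for semiabelian varieties is
exponential in the rank~$r$ of the group of points. We prove that, over
number fields of bounded degree, the Bombieri--Lang conjecture implies
a bound $C(1+\e)^r$ for every $\e>0$. This holds not only for
subvarieties, but for all varieties that are proper over a semiabelian
variety, such as ramified covers. As special cases we obtain
conditional subexponential bounds for unit equations in any number of
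variables, for Thue--Mahler equations, and for squares that are sums of
three units. The proof uses no height inequalities.
\end{abstract}

\maketitle

\section*{Introduction}

Evertse, Schlickewei, and Schmidt~\cite{ESS} bounded the number of
solutions of the equation
\begin{equation}
  \label{eq:unit}
  a_1x_1+\dots+a_nx_n=1
\end{equation}
in a multiplicative group, in terms of~$n$ and the rank of the group
alone. A solution is called \emph{nondegenerate} if no nonempty subsum
of the left side vanishes.

\begin{theorem}[Evertse--Schlickewei--Schmidt \cite{ESS}]
\label{thm:ESS}
Let $K$ be a field of characteristic zero, let $a_1,\dots,a_n\in K^*$,
and let $\Gamma\subset(K^*)^n$ be a subgroup of rank~$r$.
Then~\eqref{eq:unit} has at most $\exp\bigl((6n)^{3n}(r+1)\bigr)$
nondegenerate solutions in~$\Gamma$.
\end{theorem}

Sharper bounds are known for $n=2$ \cite{BS,Evertse}, and Amoroso and
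Viada~\cite{AV} obtained $(8n)^{4n^4(n+r+1)}$ in general.
Theorem~\ref{thm:ESS} is a case of the uniform Mordell--Lang theorem,
which says that a subvariety of bounded degree meets a group of
rank~$r$ in at most $c^{r+1}$ cosets. This was proved for curves
in~\cite{DGH,Kuhne}, for abelian varieties in~\cite{GGK}, and for
semiabelian varieties by Han, Luo, and Yu~\cite{HLY}.

All of these bounds are exponential in~$r$. Bloom, Sawin, Schildkraut,
and Zhelezov~\cite[\S6]{BSSZ} recently showed that for a suitable
fixed~$n$, the number of nondegenerate solutions of~\eqref{eq:unit} can
indeed grow exponentially with~$r$. Their examples live in number
fields of growing degree, and they leave open whether the dependence on
the rank can be improved over~$\QQ$. An improvement has long been
expected for $n=2$. Erd\H{o}s, Stewart, and Tijdeman~\cite{EST}
conjectured that, for large~$s$, the equation $a+b=c$ has at most
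$\exp(s^{2/3+\e})$ coprime solutions composed of $s$ given primes.

In this paper we show that the Bombieri--Lang conjecture answers the
question for all~$n$, and for all semiabelian varieties. Once the
degree of the number field is bounded, the base of the exponential may
be taken arbitrarily close to~$1$. Our results are conditional, and the
bound $\exp(o(r))$ that we obtain falls short of the power saving
predicted in~\cite{EST}. On the other hand, we assume only the weakest,
purely qualitative, form of the conjecture. A proof of it has just been
announced; see Remark~\ref{rem:status}.

The method is as follows. A classical device, going back to Siegel,
sorts the points of~$\Gamma$ by their classes in $\Gamma/\ell\Gamma$
and lifts each class to a cover of general type. There are
about~$\ell^r$ classes, so this gives an exponential bound even if each
class contributes only boundedly many points. We instead sort
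$k$-tuples of points by the class of a single weighted sum
$w_1x_1+\dots+w_kx_k$. If the weights satisfy no short relation
modulo~$\ell$, then the corresponding cover is still of general type,
and such weights exist with~$\ell$ polynomial in~$k$. The
cost~$\ell^r$ is now shared among $k$ points, and $\ell^{1/k}\to1$. To
bound the contribution of each class we use the fibered power method of
Caporaso, Harris, and Mazur~\cite{CHM}, as extended by
Pacelli~\cite{Pacelli}, Abramovich and Voloch~\cite{AbVo}, and
Abramovich~\cite{Ab97}.

Section~\ref{sec:cases} states three concrete consequences of the main
theorem. In Section~\ref{sec:covers} we construct the weighted covers
and prove, unconditionally, that they are of general type.
Section~\ref{sec:BL} recalls the Bombieri--Lang conjecture and puts it
in the uniform shape that we need. The main theorem
(Theorem~\ref{thm:main}) is proved in Section~\ref{sec:apply}, and the
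three special cases are deduced in Section~\ref{sec:proofs}.
Section~\ref{sec:cosets} gives the subexponential form of the
Mordell--Lang theorem (Theorem~\ref{thm:ML}), and
Section~\ref{sec:final} contains some open questions.

\section{Three special cases}
\label{sec:cases}

The three results of this section assume the Bombieri--Lang conjecture,
which is stated below as Conjecture~\ref{conj:BL}. The \emph{rank} of
an abelian group~$\Gamma$ is $\dim_\QQ(\Gamma\otimes\QQ)$. The first
result concerns equation~\eqref{eq:unit}.

\begin{theorem}
\label{thm:unit}
Assume the Bombieri--Lang conjecture. For all $n,d\ge1$ and $\e>0$
there is a constant $C=C(n,d,\e)$ with the following property. If $K$
is a number field of degree at most~$d$, if $a_1,\dots,a_n\in K^*$, and
if $\Gamma\subset(K^*)^n$ is a subgroup of rank~$r$,
then~\eqref{eq:unit} has at most $C(1+\e)^r$ nondegenerate solutions
in~$\Gamma$.
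\end{theorem}

\begin{example}
Let $S$ be a set of $s$ primes and take $\Gamma=(\ZZ_S^*)^n$, which has
rank~$ns$. Then the equation $x_1+\dots+x_n=1$ has at most
$\exp(o(s))$ nondegenerate solutions in $S$-units, uniformly in~$S$. No
polynomial bound is possible. Already for $n=2$, Konyagin and
Soundararajan~\cite{KS} found arbitrarily large sets~$S$ with more than
$\exp(s^{2-\sqrt2-\e})$ solutions.
\end{example}

The second result concerns Thue--Mahler equations, for which
Evertse~\cite{Evertse} gave the first bound that is independent of the
coefficients. His bound is exponential in~$s$.

\begin{theorem}
\label{thm:TM}
Assume the Bombieri--Lang conjecture. Let $\Phi\in\ZZ[X,Y]$ be a binary
form of degree~$n$ having at least three pairwise nonproportional
linear factors over~$\bar\QQ$, and let $p_1,\dots,p_s$ be primes. Then
for every $\e>0$, at most $C(n,\e)(1+\e)^s$ pairs of coprime integers
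$(x,y)$ satisfy
\[
  |\Phi(x,y)|=p_1^{z_1}\cdots p_s^{z_s}
  \qquad\text{for some integers $z_1,\dots,z_s\ge0$.}
\]
\end{theorem}

The third result is about a ramified cover of a torus, and so lies
outside the scope of the Mordell--Lang theorem. The equation in
question is a standard test case for the conjectures on integral
points. Corvaja and Zannier~\cite{CZ} treated it over function fields.

\begin{theorem}
\label{thm:squares}
Assume the Bombieri--Lang conjecture. Let $K$ be a number field of
degree at most~$d$, let $\Gamma\subset(K^*)^2$ be a subgroup of
rank~$r$, and let $\e>0$. Then there are at most $C(d,\e)(1+\e)^r$
pairs $(u,v)\in\Gamma$ such that $1+u+v$ is a square in~$K$ and
\begin{equation}
  \label{eq:six}
  (u+1)(v+1)(u+v)(u^2-4v)(v^2-4u)(4uv-1)\ne0.
\end{equation}
\end{theorem}

\section{Orders at infinity and weighted covers}
\label{sec:covers}

All fields have characteristic zero. A variety is a reduced separated
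scheme of finite type over a field, and semiabelian varieties are
written additively. For $c\in\ZZ^k$ we put $|c|=\sum_j|c_j|$. In this
section we work over an algebraically closed field~$\Omega$.

An irreducible variety is of \emph{general type} if it is birational to
a smooth projective variety with big canonical divisor. Points count as
being of general type. An irreducible variety~$X$ is of \emph{log
general type} if there are a smooth projective variety~$\bar X$, a
simple normal crossings divisor $D\subset\bar X$, and a proper
birational morphism $\bar X\setminus D\to X$ such that $K_{\bar X}+D$
is big. This does not depend on the choice of $(\bar X,D)$. Over other
fields, these terms refer to geometrically irreducible varieties and
their extensions to an algebraic closure.

Let $G$ be a semiabelian variety, that is, an extension of an abelian
variety~$A$ by a torus~$\GG_m^\rho$. Let $\bar G\to A$ be the
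associated bundle with fiber $(\PP^1)^\rho$, and let
$\partial=\bar G\setminus G$, regarded as a reduced Cartier divisor.

Let $\Ocal\supset\Omega$ be a discrete valuation ring with fraction
field~$L$, and let $P\in G(L)$. The image of~$P$ in~$A$ is an
$\Ocal$-point. Since torsors under~$\GG_m^\rho$ over~$\Ocal$ are
trivial, this image lifts to a point $P_0\in G(\Ocal)$. Then $P-P_0$
lies in $\GG_m^\rho(L)=(L^*)^\rho$.

\begin{definition}
The \emph{order at infinity} of~$P$ is the vector $\nu(P)\in\ZZ^\rho$
formed by the valuations of the coordinates of $P-P_0$.
\end{definition}

Two choices of~$P_0$ differ by an element of $(\Ocal^*)^\rho$, so
$\nu:G(L)\to\ZZ^\rho$ is a well-defined homomorphism. Translation
by~$P_0$ identifies $(\PP^1)^\rho_\Ocal$ with the pullback of the
bundle $\bar G\to A$ to $\Spec\Ocal$. Hence, if
$\bar P:\Spec\Ocal\to\bar G$ is the extension of~$P$, then
\begin{equation}
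  \label{eq:order}
  \ord(\bar P^*\partial)=|\nu(P)|.
\end{equation}

\begin{definition}
A vector $w\in\ZZ^k$ is \emph{$h$-independent modulo~$\ell$} if there
is no nonzero $c\in\ZZ^k$ with $|c|\le h$ and
$\sum_jc_jw_j\equiv0\pmod\ell$.
\end{definition}

The next lemma is the usual Gilbert--Varshamov argument from coding
theory.

\begin{lemma}
\label{lem:weights}
For all $h,k\ge1$ there are a prime $\ell\le2(2k+1)^h$ and a vector
$w\in\ZZ^k$ that is $h$-independent modulo~$\ell$.
\end{lemma}

\begin{proof}
Choose a prime with $(2k+1)^h<\ell\le2(2k+1)^h$. A vector $c$ with
$|c|\le h$ is a sum of $h$ vectors, each of which is zero or plus or
minus a standard basis vector. So there are fewer than~$\ell$ such
vectors. Each nonzero one is nonzero modulo~$\ell$, because $h<\ell$,
and thus defines a hyperplane in~$\FF_\ell^k$. Fewer than~$\ell$
hyperplanes cannot cover~$\FF_\ell^k$.
\end{proof}

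\begin{definition}
Let $f:X\to G$ be a morphism with $X$ irreducible, let $w\in\ZZ^k$, and
let $\ell\ge1$. Define
\[
  \sigma:X^k\longrightarrow G,\qquad
  \sigma(x_1,\dots,x_k)=w_1f(x_1)+\dots+w_kf(x_k).
\]
The \emph{weighted cover} attached to these data is
\[
  Z=\bigl\{(\bfx,t)\in X^k\times G:\ell t=\sigma(\bfx)\bigr\}.
\]
\end{definition}

The projection $Z\to X^k$ is finite and \'etale, being a pullback of
multiplication by~$\ell$. In particular, each irreducible component
of~$Z$ is finite and surjective over~$X^k$. The essential point of the
following proposition is that $h$ does not depend on~$k$.

\begin{proposition}
\label{prop:gentype}
Let $X$ be of log general type and let $f:X\to G$ be proper. There is
an integer $h=h(X,f)\ge1$ such that for all $k$ and~$\ell$, and for
every $w\in\ZZ^k$ that is $h$-independent modulo~$\ell$, every
irreducible component of the weighted cover~$Z$ is of general type.
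\end{proposition}

\begin{proof}
Choose $(\bar X,D)$ as in the definition of log general type. After
blowing up inside~$D$, we may assume that $f$ induces a morphism
$\bar f:\bar X\to\bar G$. The dense open subset $\bar X\setminus D$ of
$\bar f^{-1}(G)$ is proper over~$G$, so it is all of $\bar f^{-1}(G)$.
Thus $\bar f^*\partial$ has support exactly~$D$. Fix an integer $a\ge1$
with
\[
  \bar f^*\partial\le aD.
\]
Bigness is an open condition, so there is a rational number
$\delta\in(0,1)$ such that $K_{\bar X}+(1-\delta)D$ is big. We take
$h=\lceil a/\delta\rceil$.

Let $\bar Z$ be a smooth projective model of a component of~$Z$, chosen
so that the map $\pi:\bar Z\to\bar X^k$ is a morphism. It is surjective
and generically finite. Let $\Delta=\sum_j\pr_j^*D$, which is a simple
normal crossings divisor on~$\bar X^k$, and let $R$ be the ramification
divisor of~$\pi$. Then
\[
  K_{\bar Z}\sim\pi^*\bigl(K_{\bar X^k}+(1-\delta)\Delta\bigr)
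    +\bigl(R-(1-\delta)\pi^*\Delta\bigr).
\]
The divisor $K_{\bar X^k}+(1-\delta)\Delta$ is the sum of the pullbacks
of a big divisor from all the factors, so it is big, and so is its
pullback by~$\pi$. It remains to prove that
\begin{equation}
  \label{eq:effective}
  \ord_ER\ge(1-\delta)\ord_E\pi^*\Delta
  \qquad\text{for every prime divisor $E\subset\bar Z$.}
\end{equation}
This is clear if $\pi(E)\not\subset\Delta$, so suppose that
$\pi(E)\subset\Delta$.

A local generator of $\Ocal(K_{\bar X^k}+\Delta)$ is a wedge product of
forms $dz/z$ and regular $1$-forms. Its pullback has at most a simple
pole along~$E$. Therefore
\begin{equation}
  \label{eq:logram}
  \ord_ER\ge\ord_E\pi^*\Delta-1.
\end{equation}

Now let $L$ be the function field of~$\bar Z$, with the valuation
$\ord_E$. The generic point of~$\bar Z$ gives points
$x_1,\dots,x_k\in X(L)$ and $t\in G(L)$ with $\ell t=\sum_jw_jf(x_j)$.
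Put $\nu_j=\nu(f(x_j))\in\ZZ^\rho$. Since $\nu$ is a homomorphism,
\[
  w_1\nu_1+\dots+w_k\nu_k=\ell\,\nu(t)\equiv0\pmod\ell.
\]
By~\eqref{eq:order} we have
$|\nu_j|=\ord_E(\pi^*\pr_j^*\bar f^*\partial)$. As
$\pi(E)\subset\Delta$ and $\bar f(D)\subset\partial$, some~$\nu_j$ is
nonzero. Choose a coordinate of~$\ZZ^\rho$ in which it is nonzero, and
let $c\in\ZZ^k$ be the list of the values of $\nu_1,\dots,\nu_k$ in
that coordinate. Then $c\ne0$ and $\sum_jc_jw_j\equiv0\pmod\ell$, so
$|c|>h$. Hence
\[
  a\ord_E\pi^*\Delta\ge\sum_j|\nu_j|\ge|c|>h\ge a/\delta.
\]
Thus $\delta\ord_E\pi^*\Delta>1$, and~\eqref{eq:effective} follows
from~\eqref{eq:logram}.
\end{proof}

\begin{example}
Let $X=\PP^1\setminus\{0,1,\infty\}$, embedded in~$\GG_m^2$ by
$f(x)=(x,1-x)$. Here $a=2$ and any $\delta<1/3$ is allowed, so we may
take $h=7$. The weighted cover is
\[
  t_1^\ell=\prod_{j=1}^kx_j^{w_j},\qquad
  t_2^\ell=\prod_{j=1}^k(1-x_j)^{w_j}.
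\]
It is a variety of general type and dimension~$k$, whose degree~$\ell^2$
over $(\PP^1)^k$ can be taken to be polynomial in~$k$. By comparison,
the $k$th power of a Fermat curve has degree exponential in~$k$.
\end{example}

\section{The Bombieri--Lang conjecture}
\label{sec:BL}

We use the conjecture in the following form, often called the weak Lang
conjecture; see~\cite{CHM,Lang}.

\begin{conjecture}[Bombieri--Lang]
\label{conj:BL}
Let $Y$ be a variety of general type and positive dimension over a
number field~$K$. Then $Y(K)$ is not Zariski dense in~$Y$.
\end{conjecture}

\begin{remark}
\label{rem:status}
In December 2026 Alp\"oge announced that he and a colleague have proved
Conjecture~\ref{conj:BL}; see the account in~\cite[\S1.4]{Turcas}. We
do not rely on that announcement. Any proof of the conjecture makes all
the theorems of this paper unconditional.
\end{remark}

We quote three geometric results. They are stated over~$\CC$, and we
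pass to other algebraically closed fields by the Lefschetz principle.

\begin{itemize}
\item[(G1)]
(Abramovich \cite[Theorem~0.1]{Ab97}.) Let $\Ycal\to B$ be a smooth
projective family of positive-dimensional varieties of general type,
with $B$ irreducible. Then some fibered power~$\Ycal^m_B$ admits a
dominant rational map to a positive-dimensional variety of general
type.
\item[(G2)]
(Viehweg \cite[Satz~III]{Viehweg}.) If the base and the general fiber
of a fibration are of general type, then so is the total space.
\item[(G3)]
(Hacon--McKernan--Xu \cite[Theorem~1.8]{HMX}.) Let $\bar\Xcal\to B$ be
a smooth projective family over a smooth irreducible base, and let $D$
be a reduced divisor with simple normal crossings over~$B$. Then the
volume of $K_{\bar\Xcal_b}+D_b$ is independent of~$b$.
\end{itemize}

The following lemma is well known, but we include a proof.

\begin{lemma}
\label{lem:sub}
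Let $\Omega_0\subset\Omega$ be algebraically closed fields.
\begin{itemize}
\item[\upshape(a)]
Let $Y/\Omega_0$ be of general type, and let $W\subset Y_\Omega$ be an
irreducible closed subvariety whose image in~$Y$ is dense. Then $W$ is
of general type.
\item[\upshape(b)]
Let $Y_1,\dots,Y_s$ be of general type over~$\Omega$, and let
$W\subset Y_1\times\dots\times Y_s$ be an irreducible closed subvariety
that dominates every factor. Then $W$ is of general type.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Spread $W$ out to an irreducible closed subvariety
$\Wcal\subset Y\times B$, where $B/\Omega_0$ is an irreducible affine
variety, so that $W$ is a base change of the generic fiber of
$\Wcal\to B$. The map $\Wcal\to Y$ is dominant. Let $e$ be the
dimension of its general fibers, which are subvarieties of~$B$. Enlarge
the ground field and cut~$B$ by $e$ hyperplanes that are generic
over~$\Omega_0$. Over a suitable component~$B'$ of the section we
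obtain a family~$\Wcal'$ that is dominant and generically finite
over~$Y$. Hence $\Wcal'$ is of general type. By Iitaka's easy addition
inequality, so is the geometric generic fiber of $\Wcal'\to B'$. The
generic point of~$B'$ lies over that of~$B$, so this fiber agrees
with~$W$ after an extension of scalars.

(b) By induction on~$s$, the closure~$W'$ of the image of~$W$ in the
first $s-1$ factors is of general type. The components of the geometric
generic fiber of $W\to W'$ are subvarieties of a base change of~$Y_s$
with dense image in~$Y_s$, so they are of general type by~(a). Now
apply~(G2) to the Stein factorization, whose base is generically finite
over~$W'$ and hence of general type.
\end{proof}

Ultraproducts give a convenient way to express uniformity. Let
$K_1,K_2,\dots$ be number fields of degree at most~$d$. Fix a
nonprincipal ultrafilter on~$\NN$, and say that a statement holds for
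\emph{almost all~$i$} if the set of indices where it holds belongs to
the ultrafilter. We write
\begin{itemize}
\item[$F$] for the ultraproduct of the fields~$K_i$;
\item[$F_0$] for the ultrapower of~$\QQ$.
\end{itemize}
Choosing a primitive element in each~$K_i$ shows that $[F:F_0]\le d$.
We use \L o\'s's theorem, and the fact that $F$ is
$\aleph_1$-saturated~\cite{CK}.

A variety $V/F$ is defined over a finitely generated $\QQ$-algebra
$\Lambda\subset F$. The inclusion of~$\Lambda$ is represented by
homomorphisms $\Lambda\to K_i$ for almost all~$i$, and base change
gives varieties $V_i/K_i$. The set $V(F)$ is the ultraproduct of the
sets $V_i(K_i)$. The same notation applies to morphisms and
subvarieties. A nonzero element of~$\Lambda$ has nonzero image in
almost all~$K_i$. So any property that spreads out over a dense open
subset of $\Spec\Lambda$ passes from~$V$ to almost all~$V_i$. In
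particular, spreading out a log resolution and using~(G3), we see that
\begin{equation}
  \label{eq:transfer}
  \parbox{.8\textwidth}{if $V$ is geometrically irreducible and not of
  log general type, then the same is true of almost all~$V_i$.}
\end{equation}
We shall also use, without further comment, that an irreducible variety
with a dense set of rational points is geometrically irreducible.

The next proposition repackages the uniformity arguments
of~\cite{AbVo,CHM,Pacelli}.

\begin{proposition}
\label{prop:BLF}
Assume Conjecture~\ref{conj:BL}. If $Y/F$ is a variety of general type
and positive dimension, then $Y(F)$ is not Zariski dense in~$Y$.
\end{proposition}

\begin{proof}
We first prove the statement with $F_0$ in place of~$F$. Suppose that
$Y(F_0)$ is dense. We may assume that $Y$ is smooth and projective.
Then $Y$ is the base change of a smooth projective family
$\Ycal\to B=\Spec\Lambda$ of varieties of general type, where
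$\Lambda\subset F_0$ is a smooth $\QQ$-algebra. Let $m\ge1$, and let
$V$ be a nonempty open subset of the irreducible
$\QQ$-variety~$\Ycal^m_B$. It meets the generic fiber over~$B$, and
$Y^m(F_0)$ is dense in~$Y^m$, so $V(F_0)\ne\emptyset$. By \L o\'s's
theorem, $V(\QQ)\ne\emptyset$. Thus $\Ycal^m_B(\QQ)$ is dense for
every~$m$. In particular, $B$ is geometrically irreducible.

By~(G1), some $\Ycal^m_B$ dominates a positive-dimensional variety of
general type over~$\CC$. Spreading out this variety and the rational
map, and then specializing, we may take both to be defined over a
number field. This contradicts Conjecture~\ref{conj:BL}.

Now let $Y$ be defined over~$F$ and suppose that $Y(F)$ is dense. We
may assume that $Y$ is affine. Let $Y'=\Res_{F/F_0}Y$, so that
$Y'(F_0)=Y(F)$. Some irreducible component~$W$ of the Zariski closure
of $Y'(F_0)$ has the property that $W_F$ dominates~$Y$. The set
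$W(F_0)$ is dense in~$W$, so $W$ is geometrically irreducible. Over an
algebraic closure of~$F_0$, the variety~$Y'$ is the product of the
conjugates of~$Y$. Since $W$ is stable under the Galois group, it
dominates every factor. By Lemma~\ref{lem:sub}(b), it is of general
type, and it has positive dimension. This contradicts the case already
treated.
\end{proof}

\section{Applying the conjecture to weighted covers}
\label{sec:apply}

We keep the fields $K_i$ and~$F$, and we assume
Conjecture~\ref{conj:BL}. Let $G/F$ be a semiabelian variety of
dimension~$g$, let $X/F$ be a variety of log general type and positive
dimension, and let $f:X\to G$ be a proper morphism. These data are
defined over a countable subfield $F_1\subset F$. Let $h$ be the
integer given by Proposition~\ref{prop:gentype} over~$\bar F_1$.

Fix $\e>0$, and choose $k$ so large that $2(2k+1)^h\le(1+\e)^k$. By
Lemma~\ref{lem:weights} there are a prime~$\ell$ with
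\begin{equation}
  \label{eq:ell}
  \ell^{1/k}\le1+\e
\end{equation}
and a vector $w\in\ZZ^k$ that is $h$-independent modulo~$\ell$. Let
$\sigma:X^k\to G$ and $Z$ be the associated weighted sum and weighted
cover.

\begin{lemma}
\label{lem:classes}
There are a nonempty open subset $U\subset X^k$ and an integer $m\ge1$
such that for every $\tau\in G(F)$, at most $m$ points $\bfx\in U(F)$
satisfy $\sigma(\bfx)\in\tau+\ell G(F)$.
\end{lemma}

\begin{proof}
Call a point of $X^k(F)$ \emph{generic} if it lies in no proper closed
subset defined over~$F_1$. There are only countably many such subsets.
If the lemma were false, then by saturation there would be a single
$\tau\in G(F)$ and infinitely many generic points~$\bfx$ with
$\sigma(\bfx)\in\tau+\ell G(F)$. For each of them choose
$t_\bfx\in G(F)$ with
\[
  \ell t_\bfx=\sigma(\bfx)-\tau.
\]
The Zariski closure in $X^k\times G$ of the points $(\bfx,t_\bfx)$ has
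an irreducible component~$W$ of positive dimension. The points
$(\bfx,t_\bfx)$ lying in~$W$ are dense in it, so $W$ is geometrically
irreducible.

Choose $t_0\in G(\bar F)$ with $\ell t_0=\tau$. The translation
$(\bfx,t)\mapsto(\bfx,t+t_0)$ carries $W_{\bar F}$ isomorphically onto
a closed subvariety~$W'$ of~$Z_{\bar F}$. Then $W'\subset Z'_{\bar F}$
for some irreducible component~$Z'$ of~$Z_{\bar F_1}$, and $Z'$ is of
general type by Proposition~\ref{prop:gentype}. The variety~$W'$
contains a point lying over a generic point~$\bfx$. Since $Z'\to X^k$
is finite, that point maps to the generic point of~$Z'$. By
Lemma~\ref{lem:sub}(a), $W'$ is of general type, and therefore so
is~$W$. But $W(F)$ is dense in~$W$, contrary to
Proposition~\ref{prop:BLF}.
\end{proof}

For almost all~$i$, let $\Gamma_i\subset G_i(K_i)$ be a subgroup of
rank at most $r_i<\infty$, and put
\[
  \Sigma_i=\{x\in X_i(K_i):f_i(x)\in\Gamma_i\}.
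\]
Every finite subgroup of $G_i(K_i)$ is generated by $2g$ elements.
Hence every finitely generated subgroup of~$\Gamma_i$ is generated by
$r_i+2g$ elements, and so
\[
  \#(\Gamma_i/\ell\Gamma_i)\le\ell^{r_i+2g}.
\]
By \L o\'s's theorem, the conclusion of Lemma~\ref{lem:classes} holds
over almost all~$K_i$, with the same~$m$. Since $\sigma_i$ maps
$\Sigma_i^k$ into~$\Gamma_i$, we obtain
\begin{equation}
  \label{eq:tuples}
  \#\bigl(\Sigma_i^k\cap U_i\bigr)\le M_i:=m\,\ell^{r_i+2g}
  \qquad\text{for almost all $i$.}
\end{equation}
We now extract a $k$th root from this inequality.

\begin{proposition}
\label{prop:step}
In the above situation, there are a proper closed subset $X'\subset X$,
defined over~$F$, and a real number~$C$ such that
\[
  \#(\Sigma_i\setminus X'_i)\le C(1+\e)^{r_i}
  \qquad\text{for almost all $i$.}
\]
\end{proposition}

\begin{proof}
For $0\le j\le k$, let $U^{(j)}\subset X^j$ be the image of~$U$ under
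projection to the first $j$ factors. Projections are flat, so these
sets are open. We have $U^{(0)}=\Spec F$ and $U^{(k)}=U$. Consider, for
$1\le j\le k$, the statement
\begin{itemize}
\item[$(*)_{i,j}$]
for every $y\in U_i^{(j-1)}(K_i)$, more than $M_i^{1/k}$ points
$x\in\Sigma_i$ satisfy $(y,x)\in U_i^{(j)}$.
\end{itemize}
If $(*)_{i,j}$ holds for all~$j$, then by choosing coordinates one at a
time we find more than~$M_i$ points in $\Sigma_i^k\cap U_i$.
By~\eqref{eq:tuples}, there is therefore a~$j$ such that $(*)_{i,j}$
fails for almost all~$i$. The points~$y_i$ at which it fails define a
point $y\in U^{(j-1)}(F)$. The fiber of $U^{(j)}$ over~$y$ is a
nonempty open subset of~$X$. Let $X'$ be its complement. Then for
almost all~$i$,
\[
  \#(\Sigma_i\setminus X_i')\le M_i^{1/k}
  =(m\ell^{2g})^{1/k}\,\ell^{r_i/k},
\]
and we conclude by~\eqref{eq:ell}.
\end{proof}

Iterating Proposition~\ref{prop:step} leaves only points on
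subvarieties that are not of log general type.

\begin{definition}
Let $X$ be a variety over a number field~$K$. The \emph{special set}
$\Sp(X)$ is the union of the irreducible closed subvarieties
of~$X_{\bar K}$ that have positive dimension and are not of log general
type.
\end{definition}

Here is our main result, with all of its hypotheses.

\begin{theorem}
\label{thm:main}
Assume the Bombieri--Lang conjecture. Let $B$ be a variety over~$\QQ$,
let $\Gcal\to B$ be a semiabelian scheme, and let $f:\Xcal\to\Gcal$ be
a proper morphism. For every $d\ge1$ and $\e>0$ there is a constant
$C=C(f,d,\e)$ with the following property. If $K$ is a number field of
degree at most~$d$, if $b\in B(K)$, and if $\Gamma\subset\Gcal_b(K)$ is
a subgroup of finite rank~$r$, then
\[
  \#\bigl\{x\in\Xcal_b(K)\setminus\Sp(\Xcal_b):f(x)\in\Gamma\bigr\}
  \le C(1+\e)^r.
\]
\end{theorem}

\begin{proof}
Suppose not. Then for each~$i$ there are $K_i$, $b_i$, and $\Gamma_i$
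of rank~$r_i$ for which the left side exceeds $i(1+\e)^{r_i}$. Form the
ultraproduct~$F$. The points~$b_i$ define a point $b\in B(F)$. Put
$G=\Gcal_b$. We claim that for every closed subvariety $X\subset\Xcal_b$
there is a real number~$C$ such that
\begin{equation}
  \label{eq:claim}
  \#\bigl\{x\in X_i(K_i)\setminus\Sp(X_i):f(x)\in\Gamma_i\bigr\}
  \le C(1+\e)^{r_i}
\end{equation}
for almost all~$i$. Taking $X=(\Xcal_b)_{\mathrm{red}}$ then gives a
contradiction, since the ultrafilter is nonprincipal.

We argue by induction on $\dim X$, the case of dimension zero being
clear. The special set of a closed subvariety of~$X_i$ is contained
in $\Sp(X_i)$. So we may treat the irreducible components of~$X$
separately, and we may discard any closed subset of smaller dimension.
Let $X$ be irreducible of positive dimension. There are three cases.

If $X$ is not geometrically irreducible, then $X(F)$ lies in a proper
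closed subset~$X'$. Hence $X_i(K_i)\subset X_i'$ for almost all~$i$,
and we are done by induction. If $X$ is geometrically irreducible but
not of log general type, then by~\eqref{eq:transfer} the set
in~\eqref{eq:claim} is empty for almost all~$i$. Finally, if $X$ is of
log general type, we apply Proposition~\ref{prop:step} to $f:X\to G$,
and then the induction hypothesis to~$X'$.
\end{proof}

\begin{example}
Take the family of affine curves $y^2=x^3+Ax+B$, $x\ne0$, with
$4A^3+27B^2\ne0$, and the finite map~$x$ to~$\GG_m$. The special sets
are empty. So on any such elliptic curve over~$\QQ$, at most
$C(\e)(1+\e)^r$ rational points have $x$-coordinate in a given subgroup
of~$\QQ^*$ of rank~$r$. The bound depends neither on the curve nor on
its Mordell--Weil rank.
\end{example}

\section{Proofs of Theorems~\ref{thm:unit}, \ref{thm:TM},
and~\ref{thm:squares}}
\label{sec:proofs}

For subvarieties of semiabelian varieties, the special set is described
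by the following result, which goes back to Ueno and Iitaka;
see~\cite{Ab94}.

\begin{itemize}
\item[(G4)]
An irreducible closed subvariety of a semiabelian variety, over an
algebraically closed field of characteristic zero, is of log general
type if and only if its stabilizer under translation is finite.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
We apply Theorem~\ref{thm:main} with
\[
  B=\Spec\QQ,\qquad\Gcal=\GG_m^n,\qquad
  \Xcal=\{z_1+\dots+z_n=1\}\subset\GG_m^n,
\]
and with the group generated by~$\Gamma$ and $(a_1,\dots,a_n)$. This
group has rank at most $r+1$ and contains the point
$z=(a_1x_1,\dots,a_nx_n)$ attached to any solution in~$\Gamma$.

Suppose that $z\in\Sp(\Xcal)$. By~(G4), $\Xcal$ contains a translate
through~$z$ of a one-dimensional subtorus. Hence $\sum_jz_jt^{e_j}=1$
identically in~$t$, for some nonzero $(e_1,\dots,e_n)\in\ZZ^n$. The
coefficient of any nonzero power of~$t$ that occurs is then a vanishing
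subsum. So nondegenerate solutions give points outside $\Sp(\Xcal)$,
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TM}]
Write $\Phi=L_1L_2L_3\Psi$, where $L_1,L_2,L_3$ are pairwise
nonproportional linear forms and all four factors are defined over a
number field~$K$ of degree at most~$n^3$. Let $S$ be the set of places
of~$K$ lying over $\infty,p_1,\dots,p_s$. Then $\#S\le n^3(s+1)$.

Let $(x,y)$ be a solution and let $\gp\notin S$. For a polynomial, let
$|\cdot|_\gp$ denote the largest absolute value of a coefficient. By
Gauss's lemma,
\[
  1=|\Phi(x,y)|_\gp\le|L_1|_\gp|L_2|_\gp|L_3|_\gp|\Psi|_\gp
   =|\Phi|_\gp\le1.
\]
So equality holds in each of the bounds
$|L_j(x,y)|_\gp\le|L_j|_\gp$. It follows that the values of~$L_j$ at
any two solutions differ by multiplication by an $S$-unit.

We have $L_3=c_1L_1+c_2L_2$ with $c_1,c_2\in K^*$. The pairs
\[
  \left(\frac{c_1L_1(x,y)}{L_3(x,y)},\,
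        \frac{c_2L_2(x,y)}{L_3(x,y)}\right)
\]
are thus nondegenerate solutions of $z_1+z_2=1$ that lie in a single
coset of $(\Ocal_{K,S}^*)^2$. This group has rank at most $2n^3(s+1)$,
and each pair determines $(x,y)$ up to sign. Now apply
Theorem~\ref{thm:unit}, with $\e$ replaced by a number $\e'>0$
satisfying $(1+\e')^{2n^3}\le1+\e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:squares}]
We apply Theorem~\ref{thm:main} to the smooth surface
\[
  X=\{(u,v,y)\in\GG_m^2\times\mathbb{A}^1:y^2=1+u+v\}
\]
and its finite projection to~$\GG_m^2$. We must show that no point of
$\Sp(X)$ satisfies~\eqref{eq:six}.

First, $X$ itself is of log general type. Indeed, consider the
bicanonical forms
\[
  \frac{\lambda}{1+u+v}
  \left(\frac{du}{u}\wedge\frac{dv}{v}\right)^{\otimes2},
  \qquad\lambda\in\{1,u,v\}.
\]
They are regular on~$X$, because $du\wedge dv=2y\,du\wedge dy$. They
are pullbacks of sections of $2(K_{\PP^2}+T)$, where $T$ is the simple
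normal crossings divisor formed by the three coordinate lines and the
line $1+u+v=0$. So they have poles of order at most two along the
boundary of any smooth compactification of~$X$. Their ratios define a
generically finite map, which proves the assertion.

Next let $Y\subset X$ be an irreducible closed curve that is not of log
general type. It admits a nonconstant map to a torus, so its
normalization is~$\GG_m$. On the normalization we have
\[
  u=\alpha t^i,\qquad v=\beta t^j,\qquad y\in\bar\QQ[t,t^{-1}],
\]
with $\alpha\beta\ne0$ and $(i,j)\ne(0,0)$. If $y$ has at least three
terms, then $y^2$ has at least four, namely its two highest and its two
lowest. So $y$ has at most two terms, and $y^2$ cannot have exactly
two.

If two of the exponents $0,i,j$ coincide, then the two corresponding
terms of $1+u+v$ must therefore cancel. This gives
$(u+1)(v+1)(u+v)=0$ on~$Y$. If the exponents are distinct, then $y$ is
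a binomial. In that case the square of one of $1,u,v$ is four times the
product of the other two, and so $(u^2-4v)(v^2-4u)(4uv-1)=0$ on~$Y$.
\end{proof}

\section{Cosets in semiabelian varieties}
\label{sec:cosets}

For subvarieties of semiabelian varieties we can also account for the
special set. By a \emph{coset} we mean a translate of a connected
algebraic subgroup, possibly a single point. Over fields of bounded
degree, the following result replaces the exponential bound
of~\cite{HLY} by a subexponential one.

\begin{theorem}
\label{thm:ML}
Assume the Bombieri--Lang conjecture. Let $B$ be a variety over~$\QQ$,
let $\Gcal\to B$ be a semiabelian scheme, and let $\Xcal\subset\Gcal$
be a closed subvariety. For every $d\ge1$ and $\e>0$ there is a
constant $C=C(\Xcal,\Gcal,d,\e)$ with the following property. If $K$ is
a number field of degree at most~$d$, if $b\in B(K)$, and if
$\Gamma\subset\Gcal_b(K)$ is a subgroup of finite rank~$r$, then
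$\Xcal_b(K)\cap\Gamma$ is covered by at most $C(1+\e)^r$ cosets
contained in~$\Xcal_b$.
\end{theorem}

\begin{proof}
As in the proof of Theorem~\ref{thm:main}, we pass to the ultraproduct
of a sequence of counterexamples. It is then enough to prove the
following statement. Let $G/F$ be any semiabelian variety, let
$X\subset G$ be a closed subvariety, and let
$\Gamma_i\subset G_i(K_i)$ be subgroups of rank at most~$r_i$. Then
there is a real number~$C$ such that, for almost all~$i$, the set
$X_i(K_i)\cap\Gamma_i$ is covered by at most $C(1+\e)^{r_i}$ cosets
contained in~$X_i$.

We use induction on $\dim X$, for all $G$ and all~$\Gamma_i$
simultaneously. As before, we may assume that $X$ is geometrically
irreducible of positive dimension. Let $H$ be the identity component of
its stabilizer, which is defined over~$F$.

If $H=0$, then $X$ is of log general type by~(G4).
Proposition~\ref{prop:step}, applied to the inclusion of~$X$ in~$G$,
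shows that all but $C(1+\e)^{r_i}$ points of $X_i(K_i)\cap\Gamma_i$ lie
in~$X_i'$ for almost all~$i$. Each of the excluded points is a coset,
and the induction hypothesis applies to~$X'$.

If $H\ne0$, then $X$ is the inverse image of the closed subvariety
$X/H$ of the semiabelian variety $G/H$, and $\dim X/H<\dim X$. The
image of~$\Gamma_i$ in $(G/H)_i(K_i)$ has rank at most~$r_i$, so the
induction hypothesis applies to $X/H$. For almost all~$i$, the inverse
image of a coset contained in $(X/H)_i$ is a coset contained in~$X_i$.
These inverse images give the required covering.
\end{proof}

\section{Final remarks and questions}
\label{sec:final}

The examples of~\cite{BSSZ} show that the bound on $[K:\QQ]$ cannot be
removed from Theorems~\ref{thm:unit}, \ref{thm:main}, and~\ref{thm:ML}.
In our argument it is used only in Proposition~\ref{prop:BLF}, where we
restrict scalars from $F$ to~$F_0$.

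For each fixed~$k$, the proof of Proposition~\ref{prop:step} gives an
exponential base of size $1+O\bigl((\log k)/k\bigr)$. The accompanying
constant involves the integer~$m$ of Lemma~\ref{lem:classes}, and we
have no control over the way that $m$ grows with~$k$. This is why we
obtain $\exp(o(r))$ with no rate.

\begin{question}
In Theorem~\ref{thm:main}, can $C(1+\e)^r$ be replaced by
$C\exp(r^{1-\eta})$ for some $\eta=\eta(f,d)>0$?
\end{question}

The morphism to a semiabelian variety is what allows $k$ points to
share one descent class. It is natural to ask whether it can be
dispensed with.

\begin{question}
Does Conjecture~\ref{conj:BL} imply that every variety~$X$ of log
general type over~$\QQ$ has $\exp(o(\#S))$ points outside $\Sp(X)$ that
are $S$-integral on a fixed model?
\end{question}

\end{document}
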